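# Frobenius kernel cohomology in good characteristic, and the derived Kan extension of Schur functors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a general linear group in any characteristic $p$, or a simply connected semisimple group in good characteristic $p$. We prove that $\mathrm{RHom}_{G_1}(\Delta(\nu),\nabla(\lambda))$ is formal and that its cohomology has a good filtration. For $GL_n$, and for semisimple groups in very good characteristic, we compute the multiplicities and the ring $H^*(G_1,k)$. No bound by the Coxeter number is needed. As an application, the derived Kan extension of every Schur functor along the Frobenius twist is formal, and its graded character is a Lascoux–Leclerc–Thibon polynomial.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p$. Call $G$ *standard* if it is a product of general linear groups and of simple simply connected groups for which $p$ is very good. Let $G_1$ be the Frobenius kernel, $\dot G=G/G_1$, and $h$ the Coxeter number. Write $M^{(1)}$ for the inflation of a $\dot G$-module $M$. For dominant weights $\nu,\lambda$ put
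$$C(\nu,\lambda)=\mathrm{RHom}_{G_1}(\Delta(\nu),\nabla(\lambda))\in D^+(\mathrm{Rep}\,\dot G),$$
where $\Delta$ and $\nabla$ denote Weyl and induced modules. A *good filtration* is a filtration by induced modules.

### Previous results

Chałupnik [Ch] proved Touzé's Collapsing Conjecture using the derived right adjoint $\mathbf K_i$ of the $i$-th Frobenius twist on strict polynomial functors. His wider aim was to compute Ext groups between twisted Weyl and Schur functors. He suggested that $\mathbf K_i(S_\lambda)$ is always formal with a good filtration. For $i=1$ he computed it when $\lambda$ has empty $p$-core and only one nonempty component in its $p$-quotient.

This is part of an older problem. Donkin [D1] conjectured that Frobenius kernel cohomology preserves good filtrations. Van der Kallen [vdK] found a counterexample, but the central case $H^*(G_1,\nabla(\lambda))$ remained open; see [N]. The best results I know are the following, most of them surveyed in [Be, T].

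- For $p>h$, the ring $H^*(G_1,k)$ is the coordinate ring of the nilpotent cone [FP, AJ], and $H^*(G_1,\nabla(\lambda))$ has a good filtration [AJ, KLT]. Graded geometric models of blocks are also available in this range [AR, ACR].
- For $p\le h$ and general $\lambda$, the groups $H^i(G_1,\nabla(\lambda))$ were known for $SL_2$, for $i\le2$ (Jantzen, Bendel–Nakano–Pillen, Wright), and for $i=3$ under restrictions on $p$.
- Bendel, Nakano, Parshall and Pillen [BNPP] computed $H^*(G_1,k)$ for odd very good $p$, assuming that $H^{>0}(T^*(G/P),\mathcal O)=0$ for a certain parabolic $P$. Their unconditional results cover roughly $p>h/2$. In type A this vanishing is also accessible by Frobenius splitting [MvdK].

### New results

**Theorem A.** *Let $G$ be standard and let $\nu,\lambda$ be dominant.*

1. *Each $\dot G$-module $\mathrm{Ext}^i_{G_1}(\Delta(\nu),\nabla(\lambda))$ has a good filtration.*
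2. *The complex $C(\nu,\lambda)$ is isomorphic to the direct sum of its shifted cohomology modules.*
3. *The multiplicities are given by the Hecke algebra polynomials defined in §2.3:*
$$\sum_i\big(\mathrm{Ext}^i_{G_1}(\Delta(\nu),\nabla(\lambda)):\nabla(-w_0\mu)\big)\,v^i=c^\mu_{\nu,\lambda}(v).$$

*Parts 1 and 2 also hold for every simply connected semisimple group in good characteristic.*

**Theorem B.** *Let $G$ be standard. Let $P$ be a parabolic subgroup whose Levi root system is conjugate to $\{\alpha: p\mid\langle\rho,\alpha^\vee\rangle\}$. Then $H^{>0}(T^*(\dot G/\dot P),\mathcal O)=0$, $H^{\rm odd}(G_1,k)=0$, and*
$$H^{2\bullet}(G_1,k)\cong k[T^*(\dot G/\dot P)]$$
*as graded $\dot G$-algebras. For $GL_n$, with any $n$ and $p$, this is the coordinate ring of the variety $\{x\in\mathfrak{gl}_n:x^p=0\}$.*

Together these give a collapsing theorem with no stability range. For every rational $\dot G$-module $M$, naturally in $M$,
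$$H^m(G,M^{(1)})\cong\bigoplus_{i+2j=m}H^i\big(\dot G,\ k[T^*(\dot G/\dot P)]_j\otimes M\big).$$

Index Schur functors $S_\lambda$ and Weyl functors $W_\lambda$ by highest weight, so that $S_{(d)}$ is the symmetric power. This is conjugate to the convention in [Ch]. The LLT polynomial [LLT] is
$$\mathcal G_\lambda(x;v)=\sum_{\mathsf T}v^{\mathrm{spin}(\mathsf T)}x^{\mathsf T}.$$
The sum runs over semistandard $p$-ribbon tableaux of shape $\lambda$, and each ribbon contributes its number of rows minus one to the spin.

**Theorem C.** *For every $p$ and every $\lambda\vdash pd$, the complex $\mathbf K_1(S_\lambda)$ is formal. Its cohomology is filtered by Schur functors and has graded character $\mathcal G_\lambda(x;v)$. For $\mu\vdash d$ and $j\ge0$,*
$$\sum_i\dim\mathrm{Ext}^i\big(W_\mu^{(j+1)},S_\lambda^{(j)}\big)v^i=\Big\langle \mathcal G_\lambda\big[x(1+v^{2p}+v^{4p}+\dots+v^{2p(p^j-1)});v\big],\ s_\mu\Big\rangle .$$

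The brackets denote plethystic substitution. The new range in Theorems A and B is $p\le h$, which is the range Theorem C requires. I do not treat bad primes, higher Frobenius kernels, or $\mathbf K_i$ for $i\ge2$.

### Method

For $p<h$ there are no regular blocks. We use a category of coherent sheaves in place of one, and map it to every block. A rigidity argument gives the blocks $\mathbb Z/q$-gradings for arbitrarily large $q$. We show that the relevant Ext groups are pure for these gradings, which forces both formality and good filtrations.

Several ideas are borrowed. The use of the Steinberg block and the Calabi–Yau argument in §7 come from [BMR]. Section 3 adapts the exotic tilting sheaves of Bezrukavnikov, Dodd and Mautner–Riche [MR]. The principle that rigid bundles are equivariant is due to Kaledin and Vologodsky. The local argument in Proposition 4.4 follows Van den Bergh's treatment of flops. Polynomials like those of §2.3 appear in [GH].

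## 2. Preliminaries

### 2.1 Notation

Let $G$ be standard, with maximal torus $T$, weight lattice $X$, Weyl group $W$ and $N$ positive roots. The Borel subgroup $B$ corresponds to the negative roots. Fix $\rho\in X$ with $\langle\rho,\alpha^\vee\rangle=1$ for all simple $\alpha$. Let $\mathrm{St}$ be the Steinberg module with lowest weight $-(p-1)\rho$. Dots denote Frobenius twists of groups and Lie algebras.

Let $U=U(\mathfrak g)$. Its $p$-centre is $S=k[Y]$, where $Y=\dot{\mathfrak g}^*$. For a parabolic $P\supset B$ with Levi factor $L$ and nilradical $\mathfrak n_P$, put
$$Y_P=\dot{\mathfrak n}_P^{\perp},\qquad \pi_P:\widetilde Y_P=\dot G\times^{\dot P}Y_P\to Y.$$
Write $\mathfrak n=\mathfrak n_B$, $\widetilde Y=\widetilde Y_B$ and $\widetilde{\mathcal N}=\dot G\times^{\dot B}\dot{\mathfrak b}^\perp$.

### 2.2 Known facts

**(F1)** [J2, §9]. The algebra $U$ is free of finite rank over $S$. We have $U^G\cong k[\mathfrak t^*]^W$, where $c\in U^G$ acts by $c(\tau)$ on any $\mathfrak n$-invariant vector of weight $\rho+\tau$. Also $S^G\cong k[\dot{\mathfrak t}^*]^W$. The inclusion $S^G\subset U^G$ is induced by the Artin–Schreier map $\mathfrak t^*\to\dot{\mathfrak t}^*$, which is étale with kernel $X/pX$.

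**(F2)** [P], [J2, §7]. A finite-dimensional $U$-module with regular $p$-character has dimension divisible by $p^N$. Hence baby Verma modules with regular $p$-character are simple.

**(F3)** [St]. Stabilizers in $W$ of points of $X/pX$ are conjugate to standard parabolic subgroups. So each orbit has a representative $\zeta$ which is a character of some $P\supset B$ and whose stabilizer modulo $p$ is $W_L$. Fix one such pair $(\zeta,P)$ for each orbit.

**(F4)** [J3, §13], [R2, §3]. The variety $\widetilde Y_P$ is smooth with trivial canonical bundle. The map $\pi_P$ is small: for $d\ge1$, the locus with fibres of dimension $d$ has codimension $>2d$. The non-regular loci in $Y$ and $\widetilde Y$ have codimension at least two. Finally,
$$\widetilde Y_{P,\rm reg}=Y_{\rm reg}\times_{\dot{\mathfrak t}^*/W}\dot{\mathfrak t}^*/W_L,$$
which is finite flat of degree $|W/W_L|$ over $Y_{\rm reg}$. This last identity follows from the case $P=B$, since the natural map is then finite and birational with smooth target.

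**(F5)** [J1, II.4.21–22], [KLT]. Good filtrations are preserved by tensor products, and $\mathrm{Sym}(\mathfrak g)$ has one. For dominant $\mu$, the complex $R\,\mathrm{ind}_B^G(\mathrm{Sym}(\mathfrak n^*)\otimes\mu)$ is a module with a good filtration.

We also use two elementary facts about tilting modules.

**(F6)** Every finite-dimensional module $E$ is a quotient of a tilting module. Indeed, $E\otimes\mathrm{St}_r\otimes\mathrm{St}_r^*$ is tilting for the $r$-th Steinberg module with $r\gg0$. Also, if $\mathrm{Ext}^{>0}(M,E)=0$ for all tilting $M$, then $E$ has a good filtration, because Weyl modules have finite right resolutions by tilting modules.

### 2.3 The polynomials

The extended affine Weyl group $W_e=W\ltimes X$ acts on $X$ on the right by
$$\eta\cdot wt_\mu=w^{-1}\eta+p\mu .$$
Its simple reflections are those of $W$, together with $s_0=t_\beta s_\beta$ for the dominant short root $\beta$ of each simple factor. They are the reflections in the walls of the alcove
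$$\mathsf a=\{\xi:-p\le\langle\xi,\alpha^\vee\rangle\le0\text{ for all }\alpha>0\}.$$
For dominant $\mu$ we have $\ell(wt_\mu)=\ell(w)+\ell(t_\mu)$.

Fix a representative $\xi\in\mathsf a\cap X$ of an orbit. By (F3), its stabilizer $W_\xi$ is generated by reflections, hence by simple reflections. Let $D_\xi$ be the set of shortest representatives of $W_\xi\backslash W_e$. *Deodhar's lemma* states that, for $y\in D_\xi$ and $s$ simple, either $ys\in D_\xi$ or $ys=s'y>y$ with $s'\in W_\xi$ simple. For dominant $\lambda$ with $\lambda+\rho\in\xi\cdot W_e$, define $y_\lambda\in D_\xi$ by $\xi\cdot y_\lambda=\lambda+\rho$.

Let $\mathcal H$ be the Hecke algebra of $W_e$ over $\mathbb Z[v^{\pm1}]$, with standard basis $H_y$ and relations $(H_s+v)(H_s-v^{-1})=0$. Its Bernstein elements satisfy $\theta_{\kappa+\kappa'}=\theta_\kappa\theta_{\kappa'}$, and $\theta_\kappa=H_{t_\kappa}$ for dominant $\kappa$. Put $\Theta_\mu=\sum_\kappa\dim\nabla(\mu)_\kappa\,\theta_\kappa$.

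Let $\mathrm{sgn}$ and $\mathrm{triv}$ be the characters $H_s\mapsto-v$ and $H_s\mapsto v^{-1}$. Over $\mathbb Q(v)$, the space
$$\mathrm{sgn}\otimes_{\mathcal H(W_\xi)}\mathcal H\otimes_{\mathcal H(W)}\mathrm{triv}$$
has basis $e_\lambda=1\otimes H_{y_\lambda}\otimes1$. The remaining double cosets, those for which $\xi\cdot y$ lies on a root hyperplane, contribute zero. Define Laurent polynomials by
$$1\otimes H_{y_\lambda}\Theta_\mu\otimes1=\sum_\nu c^\mu_{\nu,\lambda}(v)\,e_\nu .$$
If $\nu+\rho$ and $\lambda+\rho$ lie in different orbits, put $c^\mu_{\nu,\lambda}=0$. In that case $C(\nu,\lambda)=0$ by (F1).

## 3. A substitute for the regular block

Let $\mathbb G_m$ act on $Y$ so that linear functions have degree $2$. Let $\langle1\rangle$ raise degrees by one, and put $\{1\}=\langle1\rangle[1]$. Consider the derived fibre and its equivariant category
$$\mathfrak X=\widetilde{\mathcal N}\times^L_Y0,\qquad\mathcal C=D^b\mathrm{Coh}^{\dot G\times\mathbb G_m}(\mathfrak X).$$
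Concretely, $\mathcal C$ consists of $\dot B$-equivariant graded dg-modules over the exterior algebra on $\dot{\mathfrak b}$, placed in cohomological degree $-1$ and internal degree $2$. Let $\delta=\mathcal O_{\dot G/\dot B}(-\rho)\in\mathcal C$.

### 3.1 The braid action

Let $s=s_\alpha\in W$ be simple, with minimal parabolic $P_s$. Let $Z_s\subset\widetilde Y\times_{\widetilde Y_{P_s}}\widetilde Y$ be the closure of the graph of $s$ on $\widetilde Y_{\rm reg}$. Let $Z'_s$ be its fibre over $0\in\dot{\mathfrak t}^*$.

Bezrukavnikov and Riche [BR, Theorems 1.3.2 and 1.6.1, §§4–5] show that the kernels
$$J_s=\mathcal O_{Z'_s}\langle-1\rangle,\qquad\theta_\mu=\mathcal O_{\rm diag}(\mu)$$
satisfy the relations of the extended affine braid group. The same holds on $\widetilde Y$ with $Z_s$ in place of $Z'_s$. See [MR] for reductive $G$. Thus we have kernels $J_y$ for $y\in W_e$, with $J_{t_\mu}=\theta_\mu$ for dominant $\mu$, and
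$$\theta_\mu=J_s\theta_{\mu-\alpha}J_s\quad\text{when }\langle\mu,\alpha^\vee\rangle=1.\tag{1}$$

We regard these as kernels on $\widetilde{\mathcal N}\times^L_Y\widetilde{\mathcal N}$, so that they act on $\mathcal C$ by base change. The relations hold there too: each says that a convolution is the sheaf $\mathcal O_{\rm diag}$, which can be checked after pushing forward to $\widetilde{\mathcal N}\times\widetilde{\mathcal N}$. All these functors commute with tensoring by $\dot G$-modules.

Let $D\subset\widetilde{\mathcal N}$ be the divisor which is a $\mathbb P^1$-bundle over $T^*(\dot G/\dot P_s)$. Put
$$\Pi_s=\mathcal O_{D\times_{T^*(\dot G/\dot P_s)}D}(-\rho,\rho-\alpha)\langle-1\rangle .$$
We have $J_s^{-1}=\mathcal O_{Z'_s}(-\rho,\rho-\alpha)\langle-1\rangle$. The exact sequences for the two components of $Z'_s$ [R1, Lemma 6.1.1] give distinguished triangles
$$\mathrm{id}\{-1\}\to\Pi_s\to J_s,\qquad J_s^{-1}\to\Pi_s\to\mathrm{id}\{1\}.\tag{2}$$

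Now let $s_0=t_\beta s_\beta$. Lower the short root $\beta$ to a simple root $\alpha$ by simple reflections, each of which has pairing $1$ with the current root. This gives $u\in W$ with $u\alpha=\beta$ and $J_{s_\beta}=J_uJ_{s_\alpha}J_{u^{-1}}$. By (1), $\theta_\beta=J_u\theta_\alpha J_{u^{-1}}$ and $\theta_\alpha J_{s_\alpha}^{-1}=\theta_\rho J_{s_\alpha}\theta_{-\rho}$. Since $\theta_\beta=J_{s_0}J_{s_\beta}$, we obtain
$$J_{s_0}=bJ_{s_\alpha}b^{-1},\qquad b=J_u\theta_\rho.\tag{3}$$
Put $\Pi_{s_0}=b\,\Pi_{s_\alpha}b^{-1}$. Then (2) holds for every simple reflection of $W_e$.

The space of equivariant maps $\mathcal O_{Z'_s}\to\mathcal O_{\rm diag}$ is one-dimensional. So $\Pi_s$ is always the cocone of a nonzero map $J_s\to\mathrm{id}\langle-1\rangle$, unique up to scalar. This description is invariant under conjugation, so
$$J_yJ_s=J_{s'}J_y\quad\Longrightarrow\quad J_y\Pi_s\cong\Pi_{s'}J_y.\tag{4}$$

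### 3.2 Bott–Samelson objects

**Lemma 3.1.** *For $w\in W$ we have $J_w\delta\cong\delta\{\ell(w)\}$. If $M$ is a tilting $\dot G$-module, then*
$$\mathrm{Hom}(\delta\otimes M,\ J_y\delta\{n\}[i])=0\qquad(y\in W_e,\ n\in\mathbb Z,\ i>0).$$

*Proof.* The component $Z_s$ meets the diagonal in the zero locus of the coroot, a function of degree $2$. So there is an exact sequence
$$0\to\mathcal O_{\rm diag}\langle2\rangle\to\mathcal O_{\widetilde Y\times_{\widetilde Y_{P_s}}\widetilde Y}\to\mathcal O_{Z_s}\to0.$$
The middle kernel kills $\delta$, whose direct image on $\widetilde Y_{P_s}$ is zero. Hence $J_s\delta\cong\delta\{1\}$ after pushforward to $\widetilde Y$. This object has only one cohomology sheaf, so the isomorphism holds in $\mathcal C$.

Every $J_y$ has the form $b_1\theta_\mu b_2$, with $\mu$ dominant and $b_1,b_2$ in the finite braid group. By the first assertion, we may assume $J_y=\theta_\mu$. The Koszul resolution then identifies the group in question with
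$$H^i\big(\dot B,\ M^*\otimes\mathrm{Sym}^{n/2}(\dot{\mathfrak b}^*)\otimes\mu\big),$$
understood as zero unless $n\in2\mathbb Z_{\ge0}$. The module $\mathrm{Sym}(\dot{\mathfrak b}^*)$ is filtered by copies of $\mathrm{Sym}(\dot{\mathfrak n}^*)$. Now apply (F5). ∎

For a class of objects, let $\langle\!\langle\cdot\rangle\!\rangle$ denote its closure under $\{\pm1\}$, extensions and direct summands. A *word* is a composite of functors $\Pi_s$ and $J_\omega$, with $s$ simple and $\ell(\omega)=0$. Put
$$\mathcal B=\langle\!\langle\Phi\delta:\Phi\text{ a word}\rangle\!\rangle.$$
Using the first triangle in (2) if $ys>y$, and the second otherwise, we get
$$J_y\Pi_sF\in\langle\!\langle J_yF,\ J_{ys}F\rangle\!\rangle\qquad(F\in\mathcal C).\tag{5}$$
The same holds with each $J_y$ replaced by $J_{y^{-1}}^{-1}$.

**Proposition 3.2.** *If $M$ is tilting, then $\delta\otimes M\in\mathcal B$.*

*Proof.* Induction on words, using (5) and its variant, gives
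$$J_x\mathcal B\subset\langle\!\langle J_y\delta:y\in W_e\rangle\!\rangle,\qquad\mathcal B\subset\langle\!\langle J_y^{-1}\delta:y\in W_e\rangle\!\rangle .$$
Apply Lemma 3.1 to $k$, $M$ and $M^*$. For $i>0$ it gives
$$\mathrm{Hom}(\mathcal B,\mathcal B[i])=\mathrm{Hom}(\delta\otimes M,\mathcal B[i])=\mathrm{Hom}(\mathcal B,\delta\otimes M[i])=0.$$

By (2), the thick subcategory generated by $\mathcal B$ is stable under the braid group. It therefore contains every $\theta_\mu\delta$, and hence $\delta\otimes M$.

The first vanishing lets us reorder iterated extensions of shifts of $\mathcal B$. Thus $\delta\otimes M$ is a retract of an object filtered by objects of $\mathcal B[-m],\dots,\mathcal B[m]$, in that order from the bottom. By the second vanishing, the inclusion factors through the part with shifts $\le0$. By the third, the retraction from that part factors through its quotient in $\mathcal B$. So $\delta\otimes M$ is a retract of an object of $\mathcal B$. ∎

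## 4. Vector bundles from the Steinberg block

Let $R$ be the completion of $S^G$ at the origin. **In this section we extend scalars from $S^G$ to $R$ in $S,U,Y,Y_P,\widetilde Y_P$, keeping the notation.** The schemes remain regular, and (F4) persists by flatness.

By geometric reductivity, disjoint closed invariant subsets of $Y$ have disjoint closed images in the local scheme $\mathrm{Spec}\,R$. Since $\pi_P$ is proper, we obtain:

$(*)$ Every nonempty closed invariant subset of $Y$ or $Y_P$ contains $0$. Every such subset of $\widetilde Y_P$ contains the zero section.

In particular, let $E$ be a $P$-equivariant vector bundle on $Y_P$ whose fibre at $0$ is projective over $P_1$. Then all its fibres are projective. Hence $E^{P_1}$ is a vector bundle, and its formation commutes with base change.

### 4.1 Construction

By (F1), $U^G$ is now the product of the completions of $k[\mathfrak t^*]^W$ at the points $-\zeta$. Let $U_0$ be the factor of $U$ belonging to $\zeta=0$. Its fibre at $0$ is the Steinberg block $\mathrm{End}(\mathrm{St})$. By $(*)$, $U_0$ is an Azumaya algebra over $S$.

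Using (F6), choose a tilting $G$-module $V$ such that $Q=V\otimes\mathrm{St}$ maps onto every simple $G_1$-module. Then $Q$ is a projective generator for $G_1$. Put
$$\mathcal A=(\mathrm{End}\,V\otimes U_0)^{G_1},\qquad A=\mathrm{End}_{G_1}(Q).$$
The $\dot G$-equivariant algebra $\mathcal A$ is a vector bundle on $Y$, with fibre $A$ at $0$. The functor $E\mapsto(Q\otimes E)^{G_1}$ identifies $G$-modules with $\dot G$-equivariant $A$-modules.

The algebra $\mathcal A$ is the centralizer of the diagonal copy of $\mathfrak g$. So the coproduct maps $U^G$ to its centre. This map is $R$-linear because $V$ is restricted. Accordingly $\mathcal A=\prod_\zeta\mathcal A_\zeta$.

Let $M_P=U_0/U_0\mathfrak n_P$, with $P$ acting by conjugation. By the PBW theorem it is a vector bundle on $Y_P$. Its fibre at $0$ is $\mathrm{Hom}(\mathrm{St}^{\mathfrak n_P},\mathrm{St})$, which is projective over $P_1$. For a character $\eta$ of $P$, the module
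$$(V\otimes M_P\otimes k_\eta)^{P_1}$$
therefore defines a $\dot G$-equivariant vector bundle $\mathcal E^P_\eta$ on $\widetilde Y_P$. The algebra $\mathcal A$ acts on it by left multiplication. Write $\mathcal E_\eta=\mathcal E^B_\eta$.

Let $\tau:\widetilde Y\to\mathfrak t^*$ be the lift of $\widetilde Y\to\dot{\mathfrak t}^*$ through the Artin–Schreier map which vanishes on the zero section.

**Lemma 4.1.**

1. *We have $\mathcal E_{\eta+p\mu}=\mathcal E_\eta(\mu)$. The pullback of $\mathcal E^P_\eta$ to $\widetilde Y$ is $\mathcal E_\eta$.*
2. *For any $\eta,\mu\in X$ and $P\supset B$, on the zero section we have*
$$R\Gamma(\dot P/\dot B,\mathcal E_\eta(\mu))=\big(Q\otimes R\,\mathrm{ind}_B^P(\eta+(p-1)\rho+p\mu)\big)^{P_1}.$$
3. *As a $\dot T$-module, the fibre of $\mathcal E_\eta$ at the base point is $(V\otimes k_\eta)^{T_1}$. If $d_\eta$ is its dimension, then $\mathcal A$ has rank $\sum_{\eta\in X/pX}d_\eta^2$.*
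4. *An element $c\in U^G$ acts on $\mathcal E_\eta$ by the function $c(\tau-\eta)$.*
5. *At each geometric point of $\widetilde Y_{\rm reg}$, the fibre of $\mathcal E_\eta$ is zero or simple over the fibre of $\mathcal A$.*

*Proof.* (1) The first claim is immediate. At $0$, the quotient map $M_P\to M_B$ induces the restriction map
$$\mathrm{Hom}_{P_1}(\mathrm{St}^{\mathfrak n_P},Q\otimes k_\eta)\to\mathrm{Hom}_{B_1}(\mathrm{St}^{\mathfrak n},Q\otimes k_\eta).$$
This is bijective, because $\mathrm{St}^{\mathfrak n_P}=u(\mathfrak p)\otimes_{u(\mathfrak b)}\mathrm{St}^{\mathfrak n}$, where $u$ denotes the restricted enveloping algebra. Now use $(*)$.

(2) The fibre at the base point is $(Q\otimes k_{\eta+(p-1)\rho})^{B_1}$. The two functors $R\,\mathrm{ind}_{\dot B}^{\dot P}R\Gamma(B_1,-)$ and $R\Gamma(P_1,R\,\mathrm{ind}_B^P-)$ agree, since they are right adjoint to the same restriction functor. Finally, $Q$ is projective over $B_1$ and $P_1$.

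(3) As a $B_1T$-module, $\mathrm{St}\otimes k_{(p-1)\rho}=\mathrm{ind}_T^{B_1T}k$. This gives the first claim. Apply it and (1) with $P=G$, $\eta=0$ and $\mathrm{End}\,V$ in place of $V$. This gives $\operatorname{rank}\mathcal A=\dim(\mathrm{End}\,V)^{T_1}$.

(4) On $M_B$, conjugation by $\mathfrak n$ equals left multiplication, and right multiplication by $\mathfrak t$ is given by $\rho+\tau$. So the $B_1$-invariants defining $\mathcal E_\eta$ are the $\mathfrak n$-invariant vectors of weight $\rho+\tau-\eta$ in the left $U$-module $V\otimes M_B$. Apply (F1).

(5) Let $\chi\in Y_B$ be regular. Write $Z(\kappa)$ for the baby Verma module with $p$-character $\chi$ induced from the weight $\kappa$ of $\mathfrak b$. The fibre of $M_B$ is $Z=Z(\rho+\tau)$, and that of $U_0$ is $\mathrm{End}\,Z$. So $Z$, and hence $V\otimes Z$, is projective and injective over the reduced enveloping algebra.

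The fibre of $\mathcal A$ is $\mathrm{End}_U(V\otimes Z)$. By the proof of (4), the fibre of $\mathcal E_\eta$ is $\mathrm{Hom}_U(Z(\rho+\tau-\eta),V\otimes Z)$. The source is simple by (F2) and the target is injective, which proves the claim. ∎

### 4.2 Endomorphisms and gradings

**Proposition 4.2.** *For each chosen pair $(\zeta,P)$ we have $R\Gamma(\widetilde Y_P,\mathcal End\,\mathcal E^P_\zeta)=\mathcal A_\zeta$.*

*Proof.* Consider the action map
$$\mathcal A\to\prod_\zeta\pi_{P*}\mathcal End\,\mathcal E^P_\zeta.$$
By (F4) and Lemma 4.1(4), its image over $Y_{\rm reg}$ contains $\prod_\zeta\pi_{P*}\mathcal O$. Lemma 4.1(5), Burnside's theorem and Nakayama's lemma show that it is surjective there. The target has rank $\sum_\zeta|W/W_L|\,d_\zeta^2$, which is the rank of $\mathcal A$. So the map is an isomorphism over $Y_{\rm reg}$.

The source is locally free, the target is torsion-free, and the complement has codimension at least two. So the map is an isomorphism everywhere.

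Put $K=R\pi_{P*}\mathcal End\,\mathcal E^P_\zeta$ and $K'=\tau_{>0}K$. Write $(-)^\vee=R\mathcal Hom(-,\mathcal O_Y)$. Grothendieck duality and (F4) give $K^\vee\cong K$. Hence there is a triangle
$$K'^\vee\to K\to\mathcal A_\zeta^\vee.$$

Suppose $K'\ne0$, and localize at a generic point of its support. Let $e$ be the codimension of this point and $d\ge1$ the dimension of its fibre. By smallness, $e>2d$. The complex $K'$ has finite-length cohomology in degrees $1,\dots,d$. So $K'^\vee$ is nonzero and lies in degrees $\ge e-d>d$. But $K$ has no cohomology above degree $d$, and $\mathcal A_\zeta^\vee$ lies in degree $0$. This contradicts the triangle. ∎

**Proposition 4.3.** *Let $q$ be a power of $p$. After replacing $V$ by $V^{\oplus q}$, all the bundles $\mathcal E^P_\zeta$ admit $\dot G\times\mu_q$-equivariant structures, where $\mu_q\subset\mathbb G_m$ acts by scaling.*

*Proof.* The ring $R$ is $\mathbb Z/q$-graded, so $\mu_q$ acts on our schemes. Write $\mathcal E=\mathcal E^P_\zeta$. Proposition 4.2 and inflation give
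$$\mathrm{Ext}^1_{\mathrm{Coh}^{\dot G}}(\mathcal E,\mathcal E)=H^1(\dot G,\mathcal A_\zeta)\hookrightarrow H^1(G,\mathrm{End}\,V\otimes U).$$
The last group vanishes by the PBW filtration, (F5) and flat base change.

Let $a,\mathrm{pr}:\mu_q\times\widetilde Y_P\to\widetilde Y_P$ be the action and the projection. The sheaf $a_*\mathrm{pr}^*\mathcal E$ is $\dot G\times\mu_q$-equivariant. Since $k[\mu_q]=k[t]/(t-1)^q$, it has a $\dot G$-equivariant filtration with $q$ quotients, each isomorphic to $\mathcal E$. The filtration splits, so this sheaf is $\mathcal E^{\oplus q}$. That is the bundle attached to $V^{\oplus q}$. ∎

By Proposition 4.2, $\mathcal A$ and $A$ inherit $\dot G$-invariant $\mathbb Z/q$-gradings, for which the $\mathcal E_\zeta^P$ are graded modules.

### 4.3 Flops

The next statement ignores gradings.

**Proposition 4.4.** *Let $s=s_\alpha\in W$ be simple, and suppose $-p\le\langle\eta,\alpha^\vee\rangle\le0$. Then $J_s\mathcal E_\eta\cong\mathcal E_{s\eta}$ on $\widetilde Y$, as equivariant $\mathcal A$-modules.*

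*Proof.* We first show that $J_s\mathcal E_\eta$ is a vector bundle. Let $\pi:\widetilde Y\to\widetilde Y_{P_s}$ be the projection. Its fibre over the base point $o$ is the line $l=\dot P_s/\dot B$. Lemma 4.1(2) gives
$$H^1(l,\mathcal E_\eta)=0=H^0(l,\mathcal E_\eta(-\rho)).$$
So there is an isomorphism $\mathcal W|_l\cong\mathcal E_\eta|_l$, where $\mathcal W$ is a sum of copies of $\mathcal O$ and $\mathcal O(-\rho)$.

The bundle $\mathcal F=\mathcal Hom(\mathcal W,\mathcal E_\eta)$ has degrees $\ge-1$ on $l$. The fibres of $\pi$ have dimension at most one, so $R^1\pi_*\mathcal F$ vanishes near $o$. So does $R^1\pi_*(\mathfrak m_o\mathcal F)$, because $\mathfrak m_o\mathcal F$ is locally over the base a quotient of a sum of copies of $\mathcal F$. The isomorphism on $l$ therefore lifts over a neighbourhood of $o$.

Now $J_s\mathcal O=\mathcal O$, since $Z_s$ is a divisor of relative degree one in a $\mathbb P^1$-bundle over $\widetilde Y$. By (1), $J_s\mathcal O(-\rho)=\mathcal O(\alpha-\rho)$. The functor $J_s$ is local over $\widetilde Y_{P_s}$. So $J_s\mathcal E_\eta$ is a vector bundle near $l$, and everywhere by $(*)$.

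On $\widetilde Y_{\rm reg}$, the functor $J_s$ is $s^*$. The centre $U^G$ acts on both $s^*\mathcal E_\eta$ and $\mathcal E_{s\eta}$ by $c\mapsto c(\tau-s\eta)$. The corresponding central quotient of $\pi_B^*\mathcal A$ is a $W$-translate of $\mathcal End\,\mathcal E_\zeta$, by Proposition 4.2 and (F4). So it is an Azumaya algebra of rank $d_\eta^2$.

Both modules have rank $d_\eta$, so they differ by an equivariant line bundle $\mathcal L$. Extending over codimension two gives
$$J_s\mathcal E_\eta\otimes\mathcal L\cong\mathcal E_{s\eta}.$$

We have $\mathcal L=\mathcal O(\mu)$ for some $\mu$. Indeed, $Y_B$ is an affine space over a regular local ring on which $\dot B$ acts trivially. So its line bundles are trivial, and their linearizations are characters.

Finally, $s^*\mathcal O(\kappa)\cong\mathcal O(s\kappa)$ on $\widetilde Y_{\rm reg}$ by the braid group relations. Lemma 4.1(3) and the $W$-invariance of the character of $V$ show that $J_s\mathcal E_\eta$ and $\mathcal E_{s\eta}$ have the same determinant. Hence $d_\eta\mu=0$, which proves the claim. ∎

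## 5. Functors to the blocks

For $\eta\in X$ and $F\in\mathcal C$, put
$$\Psi_\eta(F)=R\Gamma(\mathfrak X,\ \mathcal E_\eta|_{\mathfrak X}\otimes F).$$
Since $\mathcal A\otimes_S^Lk=A$, this is a bounded complex of equivariant $A$-modules. We regard it as a complex of $G$-modules. The construction and Lemma 4.1 give
$$\Psi_\eta(F\otimes M)=\Psi_\eta(F)\otimes M^{(1)},\qquad\Psi_\eta\theta_\mu=\Psi_{\eta+p\mu},\qquad\Psi_\eta\delta=R\,\mathrm{ind}_B^G(\eta-\rho).\tag{6}$$

**Proposition 5.1.** *Let $\xi\in\mathsf a\cap X$.*

1. *For $w\in W$ and $\mu\in X$ we have $\Psi_\xi J_w\theta_\mu\cong\Psi_{\xi\cdot wt_\mu}$.*
2. *If a simple reflection $s\in W_e$ fixes $\xi$, then $\Psi_\xi\Pi_s=0$.*

*Proof.* (1) The correspondence $Z_s$ is symmetric and flat over $\dot{\mathfrak t}^*$. Proposition 4.4, base change and the projection formula give $\Psi_\eta J_s\cong\Psi_{s\eta}$ whenever $-p\le\langle\eta,\alpha^\vee\rangle\le0$. If $ws_\alpha>w$, then $w\alpha>0$, so $\eta=w^{-1}\xi$ satisfies this inequality. Induct on $\ell(w)$ and use (6).

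(2) Suppose $\langle\eta,\alpha^\vee\rangle=0$ with $\alpha$ simple. By Lemma 4.1(2), $\mathcal E_\eta(-\rho)$ has no cohomology on the line $\dot P_{s_\alpha}/\dot B$. So $\mathcal E_\eta$ is trivial on this line and its translates. These lines are the fibres of the $\mathbb P^1$-bundle $D\times_Y^L0$.

The object $\Pi_{s_\alpha}F$ comes from the base of this bundle by pullback and a twist of relative degree $-1$. The projection formula gives $\Psi_\eta\Pi_{s_\alpha}=0$.

This settles finite $s$. For $s=s_0$, use (3). By part (1), $\Psi_\xi b=\Psi_\eta$ with $\eta=u^{-1}\xi+p\rho$, and $\langle\eta,\alpha^\vee\rangle=\langle\xi,\beta^\vee\rangle+p=0$. ∎

## 6. Proof of Theorem A

Fix $\xi$ as in §2.3, a power $q$ of $p$, and the gradings of Proposition 4.3. The representative $\zeta$ of our orbit has the form $\xi\cdot wt_\mu$. The functor $\Psi_\zeta$ takes values in $\mathbb Z/q$-graded equivariant $A$-modules. So the formula
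$$\Psi_\xi=\Psi_\zeta\,\theta_\mu^{-1}J_w^{-1}$$
gives a graded lift of $\Psi_\xi$. We use this lift from now on. It commutes with $\{1\}$ and with tensoring by $\dot G$-modules. Put $N_y=\Psi_\xi J_y\delta$.

**Lemma 6.1.** *If $\xi\cdot y$ lies on a root hyperplane, then $N_y=0$. The object $N_{y_\lambda}$ is a graded lift of $\nabla(\lambda)$. Every nonzero $N_z$ with $z\in D_\xi$ is isomorphic to some $N_{y_\lambda}\{m\}$.*

*Proof.* By Lemma 3.1, changing $y$ within $yW$ only changes $N_y$ by a shift $\{m\}$. Choose $y=wt_\mu$ in its coset so that the alcove $\mathsf a\cdot y$ lies in the dominant chamber. Its vertex $p\mu$ is dominant, so $J_y=J_w\theta_\mu$. By Proposition 5.1 and (6), $N_y$ lifts $R\,\mathrm{ind}_B^G(\xi\cdot y-\rho)$.

This complex is zero if $\xi\cdot y$ lies on a wall of the chamber. It is $\nabla(\lambda)$ if $\xi\cdot y=\lambda+\rho$, by Kempf's theorem. This applies to $y=y_\lambda$, since $\mathsf a\cdot y_\lambda$ contains a strictly dominant weight.

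Finally, let $z\in D_\xi$ with $\xi\cdot z$ on no root hyperplane. No reflection of $W$ fixes a point of $\xi\cdot zW$, so Deodhar's lemma gives $zW\subset D_\xi$. Thus $zW$ contains some $y_\lambda$. ∎

Grade $\nabla(\lambda)$ as $N_{y_\lambda}$. We have $\Delta(\nu)[-N]=R\,\mathrm{ind}_B^G(w_0(\nu+\rho)-\rho)$, so Proposition 5.1(1) also gives a graded lift of $\Delta(\nu)$. Normalize it so that $\Delta(\nu)\to\nabla(\nu)$ has degree $0$.

**Proposition 6.2 (purity).** *If $M$ is a tilting $\dot G$-module, then $\mathrm{Ext}^i_G(\Delta(\nu),\nabla(\lambda)\otimes M^{(1)})$ is concentrated in internal degree $-i\in\mathbb Z/q$.*

*Proof.* Let $\mathcal D=\langle\!\langle N_z:z\in D_\xi\rangle\!\rangle$. We claim that $\Psi_\xi J_y\Phi\delta\in\mathcal D$ for every $y\in D_\xi$ and every word $\Phi$. Induct on the length of $\Phi$.

- If $\Phi=J_\omega\Phi'$, use $y\omega\in D_\xi$.
- If $\Phi=\Pi_s\Phi'$ and $ys\in D_\xi$, use (5).
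- If $\Phi=\Pi_s\Phi'$ and $ys\notin D_\xi$, then $ys=s'y>y$ with $s'\in W_\xi$. By (4) and Proposition 5.1(2), $\Psi_\xi J_y\Pi_s=\Psi_\xi\Pi_{s'}J_y=0$.

The claim and Proposition 3.2 give
$$\nabla(\lambda)\otimes M^{(1)}=\Psi_\xi J_{y_\lambda}(\delta\otimes M)\in\mathcal D.$$

Consider the objects $E$ for which each $\mathrm{Ext}^i_G(\Delta(\nu),E)$ lies in internal degree $-i$. This class is closed under $\{\pm1\}$, extensions and summands. It contains all $\nabla(\lambda')$, since $\mathrm{RHom}_G(\Delta(\nu),\nabla(\lambda'))$ is $k$ for $\lambda'=\nu$ and zero otherwise. By Lemma 6.1 it contains $\mathcal D$. ∎

**Parts 1 and 2.** The grading decomposes $C=C(\nu,\lambda)$ as $\bigoplus_{j\in\mathbb Z/q}C_j$ in $D^+(\mathrm{Rep}\,\dot G)$. Here $C_j$ denotes the part of internal degree $-j$. Proposition 6.2 says that, for tilting $M$,
$$\mathrm{Hom}_{\dot G}(M,C_j[i])=0\quad\text{unless } i\equiv j\pmod q.\tag{7}$$

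A cocycle in $C_j$ of degree $i$ generates a finite-dimensional module of cocycles, which is a quotient of a tilting module by (F6). So (7) implies
$$H^i(C_j)=0\quad\text{unless } i\equiv j\pmod q.\tag{8}$$

Fix $m\ge0$ and take $q>m$. By (8) there is a triangle
$$H^m(C)[-m]\to C_m\to C',\qquad C'\in D^{\ge m+q}.$$
This gives a map $H^m(C)[-m]\to C$ inducing the identity on $H^m$. The complex $C$ does not depend on $q$, so we can sum these maps over all $m$. The sum is a quasi-isomorphism, which proves part 2.

The same triangle and (7) give $\mathrm{Ext}^a_{\dot G}(M,H^m(C))=0$ for tilting $M$ and $0<a<q$. Since $q$ is arbitrarily large, (F6) proves part 1.

**Part 3.** By (2), $K_0(\mathcal C)$ is an $\mathcal H$-module, with $H_y$ acting by $J_y$ and $v$ by $\{-1\}$. For $H\in\mathcal H$, let
$$f(H)\in\mathbb Z[t]/(t^q-1)$$
be the graded Euler characteristic of $\mathrm{RHom}_G(\Delta(\nu),\Psi_\xi(-))$, evaluated on the class $H[\delta]$. Here $t$ records internal degree. The map $f$ is linear for the substitution $v\mapsto-t^{-1}$.

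Proposition 5.1(2) and Lemma 3.1 show that $f$ transforms by $\mathrm{sgn}$ on the left and by $\mathrm{triv}$ on the right. Lemma 6.1 shows that $f(H_y)=0$ when $\xi\cdot y$ lies on a root hyperplane. It also shows that $f(H_{y_\lambda})$ is $1$ for $\lambda=\nu$ and $0$ otherwise. Therefore
$$f(H_{y_\lambda}\Theta_\mu)=c^\mu_{\nu,\lambda}(-t^{-1}).$$

On the other hand, $\Theta_\mu[\delta]=[\delta\otimes\nabla(\mu)]$. By part 1,
$$\mathrm{Ext}^i_G(\Delta(\nu),\nabla(\lambda)\otimes\nabla(\mu)^{(1)})=(H^i(C)\otimes\nabla(\mu))^{\dot G}.$$
This space has dimension $(H^i(C):\nabla(-w_0\mu))$, and it lies in internal degree $-i$ by (8). It vanishes for large $i$, as do all Ext groups between finite-dimensional $G$-modules. So the two Laurent polynomials in part 3 agree, after substitution, modulo $t^q-1$ for every $q$. Hence they are equal.

**Other semisimple groups.** A simply connected semisimple group $G'$ in good characteristic is the derived group of a standard group $G$: replace each $SL_n$ by $GL_n$. Decompose under the central diagonalizable subgroup $G_1/G'_1$ of $G/G'_1$. This expresses the complex for $G'$ as the restriction to $\dot G'$ of $\bigoplus_\kappa C(\nu,\lambda+\kappa)$, where $\kappa$ runs over the characters of $G/G'$ modulo $p$. Restriction to the derived group preserves good filtrations and formality. ∎

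## 7. Proof of Theorem B

Take $(\zeta,P)$ to be the pair representing the orbit of $\rho$. Put $\mathfrak X_P=\widetilde Y_P\times^L_Y0$, and let $A_\zeta$ be the fibre of $\mathcal A_\zeta$ at $0$.

**Lemma 7.1.** *The functor $\Psi^P=R\Gamma(\mathfrak X_P,\mathcal E^P_\zeta\otimes-)$ is an equivalence from the derived category of quasi-coherent sheaves on $\mathfrak X_P$ to $D(A_\zeta)$.*

*Proof.* Extend scalars to the completion $S^\wedge$ of $S$ at $0$. Then $U_0=\mathrm{End}(\mathrm{St}^\wedge)$ for a free module $\mathrm{St}^\wedge$ lifting $\mathrm{St}$. The module $V\otimes\mathrm{St}^\wedge$ is a projective generator for the completed enveloping algebra, with endomorphism ring $\mathcal A$. So $\mathcal A_\zeta$ has finite global dimension.

By Proposition 4.2, the dual of $\mathcal E^P_\zeta$ generates a copy of $D^b(\mathcal A_\zeta)$ in $D^b\mathrm{Coh}(\widetilde Y_P)$. Its inclusion has the right adjoint $R\Gamma(\mathcal E^P_\zeta\otimes-)$.

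Since the canonical bundle is trivial, $\mathrm{RHom}(F,F')$ and $\mathrm{RHom}(F',F)$ are dual over $S^\wedge$. So the resulting semiorthogonal decomposition is orthogonal. The derived category of a connected scheme is indecomposable, so the dual of $\mathcal E^P_\zeta$ generates it.

Its restriction to $\mathfrak X_P$ is then a compact generator, with derived endomorphisms given by $\mathcal A_\zeta\otimes^L_{S^\wedge}k=A_\zeta$. ∎

Choose $w\in W$ such that $w\rho\equiv\zeta\pmod{pX}$ and $w\rho$ is dominant for $L$. Then $w\rho=\zeta+p\rho+p\mu$, with $\mu$ dominant for $L$. Let $\mathcal V$ be the direct image of $\mathcal O_{\dot G/\dot B}(\mu)$ on $\dot G/\dot P$. By Kempf's theorem it is a nonzero vector bundle, and the higher direct images vanish. Lemma 4.1 gives
$$\Psi^P(\mathcal V)=R\,\mathrm{ind}_B^G(w\rho-\rho)=k[-\ell(w)].$$
The last equality holds in every characteristic [J1, II.6.18].

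The structure sheaf of $\mathfrak X_P$ is the exterior algebra on the bundle associated with $\dot{\mathfrak n}_P$. Lemma 7.1 and the Koszul resolution therefore give an isomorphism of $\dot G$-algebras
$$H^*(G_1,k)\cong\bigoplus_{i,j}H^i\big(\dot G/\dot P,\ \mathcal End\,\mathcal V\otimes\mathrm{Sym}^j(\dot{\mathfrak n}_P^*)\big).$$
The $(i,j)$ summand has cohomological degree $i+2j$ and internal degree $-2j$. By (8) with $\nu=\lambda=0$, it vanishes unless $q\mid i$. Taking $q>\dim G/P$, we see that only $i=0$ occurs. Thus
$$H^*(G_1,k)=\Gamma\big(T^*(\dot G/\dot P),\mathcal End\,\mathcal V\big),$$
and this algebra is concentrated in even degrees. In particular it is commutative.

The moment map of $T^*(\dot G/\dot P)$ is proper. It is generically finite onto its image by Richardson's theorem. After inverting a suitable function on the image, $T^*(\dot G/\dot P)$ becomes affine and nonempty. Commutativity then forces $\mathcal V$ to have rank one. Hence $\mathcal End\,\mathcal V=\mathcal O$, which gives both the ring isomorphism and the vanishing.

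For $GL_n$, write $n=ap+b$ with $0\le b<p$. The block sizes of $L$ form the partition conjugate to $(p^a,b)$. So the moment map is birational onto the closure of the nilpotent class of type $(p^a,b)$. This closure is $\{x:x^p=0\}$, and it is normal by [D2]. ∎

## 8. Proof of Theorem C

Take $G=GL_n$ with $n\ge pd$. Evaluation on $k^n$ identifies strict polynomial functors of degrees $d$ and $pd$ with polynomial modules, and it preserves Ext groups [FS, Corollary 3.13].

**Formality and filtration.** Let $\mathrm{Pol}$ take a $\dot G$-module to its largest polynomial submodule of degree $d$. By adjunction,
$$\mathbf K_1(S_\lambda)=R\,\mathrm{Pol}\ C(0,\lambda).$$
Testing against Weyl modules shows that $R\,\mathrm{Pol}\,\nabla(\mu)$ is $S_\mu$ if $\mu$ is a partition of $d$, and zero otherwise. Theorem A now gives
$$\mathbf K_1(S_\lambda)\cong\bigoplus_iK^i[-i],$$
with each $K^i$ filtered by Schur functors.

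**The character.** Put $F=\sum_iv^i\,\mathrm{ch}\,K^i$. For a composition $a=(a_1,\dots,a_m)$ of $d$, let $\Lambda^a=\Lambda^{a_1}\otimes\dots\otimes\Lambda^{a_m}$. This is a tilting module with character $e_a$, so
$$\langle F,e_a\rangle=\sum_iv^i\dim H^i\big(G,\ \nabla(\lambda)\otimes(\Lambda^a)^{*(1)}\big).\tag{9}$$

Let $\kappa$ be dominant. By the tensor identity, $\nabla(\kappa)\otimes(\Lambda^r)^{*(1)}$ is an iterated extension of the complexes $R\,\mathrm{ind}_B^G(\kappa-p\mathbf 1_I)$. Here $I$ runs over the $r$-element subsets of $\{1,\dots,n\}$, and $\mathbf 1_I$ is the indicator vector.

In the sequence $\kappa+\rho-p\mathbf 1_I$, any two entries that are out of order differ by less than $p$. So Bott's rule is valid at each step when we sort the sequence by adjacent transpositions [J1, II.5.4]. The complex is zero if two entries coincide. Otherwise it is $\nabla(\kappa')[-e]$, where $\kappa'+\rho$ is the sorted sequence and $e$ is the number of inversions.

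On the abacus, this operation lowers $r$ beads by $p$ each. For partitions, it removes a vertical strip of $r$ ribbons. Moving the lowest bead first gives the standard tiling of the strip, and $e$ counts the beads jumped over. So $e$ is the spin of the strip.

Iterate this, and recall that $H^*(G,\nabla(\kappa'))$ is $k$ for $\kappa'=0$ and zero otherwise. The contributions to (9) are then indexed by chains of vertical ribbon strips of sizes $a_1,\dots,a_m$ from $\lambda$ to $\varnothing$. Each chain contributes in degree equal to its spin. All ribbon tilings of $\lambda$ have the same spin parity, so there is no cancellation.

Transposing diagrams, we find that (9) is the coefficient of $x^a$ in
$$v^{(p-1)d}\,\mathcal G_{\lambda'}(x;v^{-1})=\omega\,\mathcal G_\lambda(x;v).$$
This equality is the conjugation symmetry of ribbon functions [La], with $\omega$ the usual involution on symmetric functions. Thus $\langle F,e_a\rangle=\langle\mathcal G_\lambda,e_a\rangle$ for all $a$, and $F=\mathcal G_\lambda$.

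**Higher twists.** Let $A_j$ be the graded space with one basis vector in each degree $0,2,\dots,2(p^j-1)$. For a functor $E$, write $E_{A_j}=E(A_j\otimes-)$. Chałupnik proves [Ch, Corollary 3.7 and Proposition 3.1] that
$$\mathrm{Ext}^*(E^{(j)},E'^{(j)})\cong\mathrm{Ext}^*(E,E'_{A_j}),\qquad\mathbf K_1(E_{A_j})\cong(\mathbf K_1E)_{A_j^{(1)}},$$
where twisting multiplies the degrees of $A_j$ by $p$. Hence
$$\mathrm{Ext}^*\big(W_\mu^{(j+1)},S_\lambda^{(j)}\big)\cong\bigoplus_i\mathrm{Ext}^{*-i}\big(W_\mu,(K^i)_{A_j^{(1)}}\big).$$

Good filtrations are preserved by restriction to Levi subgroups and by tensor products. So each graded piece of $(K^i)_{A_j^{(1)}}$ has a good filtration. Only Hom groups therefore contribute, and their dimensions are the coefficients of $s_\mu$ in the characters. This is the stated formula. ∎
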